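\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Euc}{Euc}

\title[Simply connected manifolds without closed geodesics]{Simply connected semi-Riemannian manifolds without closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the Lyusternik--Fet theorem fails for indefinite metrics on simply connected manifolds, even under geodesic completeness. More generally, the product of any compact manifold with a suitable compact simply connected manifold carries a complete pseudo-Riemannian metric without closed geodesics. The metrics are glued from pieces which a geodesic can enter but can never leave afterwards.
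\end{abstract}
\maketitle

\section{Introduction}
A compact Riemannian manifold always carries a closed geodesic, for one of two reasons. If its fundamental group is nontrivial, one minimizes length in a free homotopy class. If it is simply connected, the minimax argument of Lyusternik and Fet \cite{LF} produces a closed geodesic from a nonzero higher homotopy group. In the second case, Gromoll and Meyer \cite{GM} obtained infinitely many closed geodesics whenever the Betti numbers of the free loop space are unbounded.

Neither argument applies to an indefinite metric, and the known existence theorems rely on additional structure. Tipler \cite{Tipler} and Galloway \cite{Galloway} found closed timelike geodesics under causality assumptions. Flores, Javaloyes and Piccione \cite{FJP} found them in the presence of a somewhere timelike Killing field. Suhr \cite{Suhr} proved existence on all compact Lorentz surfaces, and Allout \cite{Allout} on all compact locally symmetric Lorentz manifolds. The general existence question is recorded in \cite[Question~9.1.1]{BM}.

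It was answered negatively by Allout, Belkacem and Zeghib \cite{ABZ}, whose examples are incomplete quotients of $\mathrm{SL}(2,\R)$, $\Sol$ and $\Sol\times\Euc$. Allout and Chaib \cite{AC} then found a complete example on a quotient of $\Sol\times\Euc$. All these manifolds are aspherical, and the proofs use the arithmetic of their fundamental groups. They leave open the simply connected case, which is the substance of the Lyusternik--Fet theorem. No locally homogeneous example can settle that case. Indeed, a compact simply connected locally homogeneous manifold is homogeneous, so it has closed geodesics by \cite[Theorem~1.3]{ABZ}.

We settle it by a gluing construction.
\begin{theorem}\label{thm:main}
There is a compact simply connected manifold with a geodesically complete pseudo-Riemannian metric that has no closed geodesic.
\end{theorem}
The construction allows an arbitrary additional factor. By the \emph{index} of a metric we mean its number of negative squares.
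\begin{theorem}\label{thm:product}
For each $m\geq26$ there is a compact simply connected manifold $P_m$ of dimension $10m+1$ with the following property. If $X$ is a compact connected manifold and $m\geq26+2\dim X$, then $X\times P_m$ carries a geodesically complete pseudo-Riemannian metric of index $5m$ without closed geodesics.
\end{theorem}
Theorem~\ref{thm:main} is the case where $X$ is a point. We have not tried to minimize the dimension.

\subsection{Topology and closed geodesics}
Suitable choices of $X$ show that the usual Riemannian hypotheses force nothing in indefinite signature.
\begin{corollary}\label{cor:topology}
Among compact geodesically complete pseudo-Riemannian manifolds without closed geodesics, there are
\begin{enumerate}
\item manifolds with any prescribed finitely presented fundamental group;
\item simply connected manifolds of every dimension $n\geq483$;
\item simply connected manifolds whose free loop space has unbounded rational Betti numbers.
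\end{enumerate}
\end{corollary}
By \cite{GM}, every Riemannian metric on a manifold as in (3) has infinitely many closed geodesics.

\subsection{The construction}
We start from a ten-dimensional solvmanifold $N$. Its lattice, and the use of an irrational rotation together with a hyperbolic direction to exclude closed geodesics, are adapted from \cite{ABZ,AC}. We also use Hamiltonians that are linear in some of the momenta. These go back to the Riemann extensions of Patterson and Walker \cite{PW}, and a related pairing of torus fibers with a base appears in an example of D'Ambra \cite{DAmbra}.

The new steps are the following. First, $N^k$ can serve as a compact substitute for $\R^{2k}$: suitable translation-invariant metrics on $\R^{2k}\times B$ yield metrics on $N^k\times B$ without closed geodesics (Proposition~\ref{prop:compactify}). Second, if $B$ is any manifold bounded by copies of $N$, the metric of $N$ extends over $B$ with the help of such extra directions (Proposition~\ref{prop:filling}). We can therefore kill the fundamental group of one factor of $N^m$, while the other factors prevent closed geodesics from appearing. We do this for each factor in turn and glue the resulting pieces in a chain. A monotone momentum shows that no geodesic enters a piece and then leaves it, so the gluing creates no closed geodesic.

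\subsection{Further discussion}
The index of our metrics is close to half the dimension. In particular, we prove nothing about the Lorentzian completeness problem posed in \cite{AC}, and we do not know the answer to the following questions.
\begin{problem}
Does every compact simply connected Lorentz manifold have a closed geodesic? Does every pseudo-Riemannian metric on a sphere have one?
\end{problem}

\section{General construction}
\subsection{Hamiltonian conventions}
Manifolds and metrics are smooth, and have no boundary unless one is mentioned. We identify a metric $g$ on $M$ with the function $H(x,p)=\frac12g_x^{-1}(p,p)$ on $T^*M$. A metric is thus a function that is a nondegenerate quadratic form on each fiber. Geodesics are the projections of the solutions of
$$
\dot x=\partial_pH,\qquad \dot p=-\partial_xH,
$$
where the dot denotes the derivative with respect to the time $s$. Closed geodesics correspond to periodic solutions with $p\neq0$. If $M$ is compact, the metric is complete if and only if $p$ is bounded along every solution defined on a bounded interval $[0,S)$. We repeatedly use that a function which is monotone along a periodic solution is constant along it.

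We also use Whitney's immersion theorem \cite{Whitney} in its standard relative form. If $Y$ is a compact manifold, possibly with boundary, and $k\geq2\dim Y$, then an immersion into $\R^k$ defined near a closed subset of $Y$ coincides near that subset with an immersion of $Y$.

\begin{lemma}\label{lem:square}
Let $R$ be a positive semidefinite quadratic form on a vector space $U$, and let $L:U\to\R^k$ be a linear map that is injective on $\ker R$. Then $R(p)+\langle u,Lp\rangle-\frac12|u|^2$ is a nondegenerate form of index $k$ on $U\times\R^k$.
\end{lemma}
\begin{proof}
It equals $R(p)+\frac12|Lp|^2-\frac12|u-Lp|^2$.
\end{proof}

\subsection{A solvmanifold of dimension ten}
The polynomial $x^4-x^3-x^2-x+1$ is irreducible over $\Q$, since it is irreducible modulo $2$. Its roots satisfy $x+x^{-1}=(1\pm\sqrt{13})/2$, so they have the form $e^{\pm\ell}$ and $e^{\pm i\alpha}$ with $\ell>0$ and $\alpha\in\R$. The number $\alpha/\pi$ is irrational, because a root of unity has no Galois conjugate off the unit circle. The companion matrix belongs to $\mathrm{SL}(4,\Z)$ and is conjugate to the map
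$$
A(w,y,z)=(e^{i\alpha}w,\,e^{\ell}y,\,e^{-\ell}z)\qquad\text{of }\C\times\R\times\R.
$$
Hence $A$ preserves a lattice $\Lambda_0$. By irreducibility, $\Lambda_0$ meets the invariant plane $\C$ only at $0$.

Put $V=\C^2\times\R^2\times\R^2$ and $\Lambda=\Lambda_0\oplus\Lambda_0\subset V$. Let $\widetilde N=\R^2\times V$, with coordinates $(t,\varphi,w,y,z)$. Let $\Gamma$ be the group generated by the translations in $\Lambda$ and by the maps sending $(t,\varphi,w,y,z)$ to
$$
(t+\ell,\,\varphi+\alpha,\,e^{i\alpha}w,\,e^\ell y,\,e^{-\ell}z)
\qquad\text{and}\qquad (t,\,\varphi+2\pi,\,w,\,y,\,z).
$$
The quotient $N=\Gamma\backslash\widetilde N$ is a bundle over a two-torus whose fibers are eight-dimensional tori. We call the fibers \emph{vertical}, and the span of $\partial_t,\partial_\varphi$ \emph{horizontal}. When we speak of the coordinates along a curve in $N$, we mean the coordinates of a lift.

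\begin{lemma}\label{lem:lift}
Consider a $T$-periodic curve in $N$ along which $\varphi$ is constant. Then $t$ is $T$-periodic. If $y$ and $z$ are also constant, then $w$ is $T$-periodic.
\end{lemma}
\begin{proof}
The deck transformation of the curve translates $(t,\varphi)$ by $(n\ell,n\alpha+2\pi n')$ for some integers $n,n'$. The second entry vanishes, so $n=n'=0$, and the deck transformation belongs to $\Lambda$. If $y$ and $z$ are constant, it belongs to $\Lambda\cap\C^2=\{0\}$.
\end{proof}

Let $(p_t,p_\varphi,p_w,p_y,p_z)$ be the conjugate momenta, where $\C$ is identified with the Euclidean plane. Define $a_1,a_2,c_1,c_2\in\R$ and $\eta,\zeta\in\R^2$ by
$$
e^{-i\varphi}p_w=(c_1+ia_1,\,c_2+ia_2),\qquad \eta=e^tp_y,\qquad \zeta=e^{-t}p_z,
$$
and set
$$
\xi_+=(c_2,\eta)\in\R^3,\qquad \xi_-=(a_1,a_2,c_1,\zeta)\in\R^5,\qquad \xi=(\xi_+,\xi_-).
$$
The functions $p_t,p_\varphi,\xi$ are $\Gamma$-invariant and trivialize $T^*N$. The vector $\xi$ represents the restriction of a covector to the vertical space. For $\nu=1,2$, with the canonical momenta held fixed,
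\begin{equation}\label{eq:partials}
\partial_\varphi c_\nu=a_\nu,\qquad \partial_\varphi a_\nu=-c_\nu,\qquad \partial_t\eta=\eta,\qquad \partial_t\zeta=-\zeta.
\end{equation}
If a Hamiltonian $H$ does not depend on $(w,y,z)$, then $p_w,p_y,p_z$ are constant along its solutions, and
\begin{equation}\label{eq:fiber}
\dot c_\nu=a_\nu\dot\varphi,\qquad \dot w_\nu=e^{i\varphi}(\partial_{c_\nu}H+i\,\partial_{a_\nu}H),\qquad \dot y=e^t\partial_\eta H,\qquad \dot z=e^{-t}\partial_\zeta H.
\end{equation}
\begin{remark}\label{rem:mean}
Suppose that $\varphi,y,z$ are constant along a periodic solution of such a Hamiltonian. By Lemma~\ref{lem:lift} and the formula for $\dot w_\nu$, the four functions $\partial_{a_\nu}H$ and $\partial_{c_\nu}H$ then have mean zero.
\end{remark}
We endow $N$ with the metric
$$
H_N=a_1p_\varphi+a_2p_t+\tfrac12|\xi_+|^2-\tfrac12|\xi_-|^2.
$$
The momenta $c_1$ and $c_2$ occur only through their squares. We will couple them to other manifolds.

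\subsection{Models and their compactifications}
Let $B$ be a compact manifold, possibly with boundary, and write $\mu=(u,v)\in\R^k\times\R^k$. A \emph{$k$-model} on $B$ is a smooth function $K(x,p,\mu)$ on $T^*B\times\R^{2k}$ that is a nondegenerate quadratic form in $(p,\mu)$ for each $x$. Equivalently, it is a translation-invariant metric on $B\times\R^{2k}$.

A \emph{cycle} of $K$ consists of a constant $\mu$ and a $T$-periodic solution $(x,p)$, possibly constant, of the Hamiltonian $K(\cdot,\cdot,\mu)$, such that
\begin{equation}\label{eq:cycle}
\int_0^T\partial_\mu K\,ds=0.
\end{equation}
The cycle is \emph{trivial} if $p=0$ and $\mu=0$. We call $K$ \emph{acyclic} if all its cycles are trivial. This says that the metric on $B\times\R^{2k}$ has no closed geodesic. Note that a component of $\mu$ which enters $K$ only through its own square vanishes on every cycle.

We call $K$ \emph{tame} if the following holds for all $S<\infty$ and all bounded continuous maps $\mu:[0,S)\to\R^{2k}$: the covector $p$ is bounded along every solution $[0,S)\to T^*B$ of the time-dependent Hamiltonian $K(\cdot,\cdot,\mu(s))$.

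The sum of models on $B$ and $B'$, with separate parameters, is a model on $B\times B'$. It is acyclic and tame if both summands are. The form
$$
q_0(\mu)=\tfrac12\bigl(|v|^2-|u|^2\bigr)
$$
is an acyclic tame model on a point.

Denote the factors of $N^k$ by superscripts. The \emph{compactification} of a $k$-model $K$ is the function on $T^*(N^k\times B)$ given by
$$
\widehat K=\sum_{i=1}^kH_N^i+K(x,p,\mu)-q_0(\mu),\qquad\text{where } u=(c_1^1,\dots,c_1^k),\quad v=(c_2^1,\dots,c_2^k).
$$

\begin{proposition}\label{prop:compactify}
The function $\widehat K$ is a metric on $N^k\times B$, and its index is $4k$ plus the index of $K$. Moreover:
\begin{enumerate}
\item each $c_1^i$ is nondecreasing along solutions;
\item if $K$ is acyclic, then $\widehat K$ has no closed geodesic;
\item if $K$ is tame, then every solution $[0,S)\to T^*(N^k\times B)$ with $S<\infty$ is bounded.
\end{enumerate}
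\end{proposition}
\begin{proof}
The function $\widehat K$ is the sum of $K$ and of $k$ copies of
$$
a_1p_\varphi+a_2p_t-\tfrac12(a_1^2+a_2^2)+\tfrac12\bigl(|\eta|^2-|\zeta|^2\bigr),
$$
in separate variables. Each copy is nondegenerate of index $4$. This proves the first assertion.

Along a solution, $(x,p)$ solves Hamilton's equations for $K(\cdot,\cdot,\mu(s))$. In each factor $N$, dropping the superscript, \eqref{eq:partials} and \eqref{eq:fiber} give
\begin{gather*}
\dot\varphi=a_1,\qquad \dot t=a_2,\qquad \dot c_1=a_1^2,\qquad \dot p_t=-|\eta|^2-|\zeta|^2,\\
\dot p_\varphi=\sum_{\nu=1}^2\bigl(c_\nu\,\partial_{a_\nu}\widehat K-a_\nu\,\partial_{c_\nu}\widehat K\bigr).
\end{gather*}
In particular (1) holds.

Consider a periodic solution. In each factor, $c_1$ and $p_t$ are monotone, so $a_1=0$ and $\eta=\zeta=0$. Thus $\varphi,y,z$ are constant, and so are $a_2,c_1,c_2$. By Lemma~\ref{lem:lift}, $t$ is periodic, hence $a_2=0$. By Remark~\ref{rem:mean}, the functions
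$$
\partial_\mu K,\qquad \partial_{a_1}\widehat K=p_\varphi,\qquad \partial_{a_2}\widehat K=p_t
$$
have mean zero. Therefore $(\mu,x,p)$ is a cycle of $K$. If $K$ is acyclic, then $p=0$ and $\mu=0$, so $\xi=0$ in each factor. Then $p_t$ and $p_\varphi$ are constant, hence zero. This proves (2).

Finally, consider a solution on $[0,S)$. Since $p_w$ is constant, the $a_\nu$ and $c_\nu$ are bounded. Hence $\mu$ and $t$ are bounded, and so are $\eta$, $\zeta$ and $p_t$. If $K$ is tame, then $p$ is bounded. The equation for $p_\varphi$ is now affine with bounded coefficients, which proves (3).
\end{proof}

\subsection{Gradient models}
\begin{lemma}\label{lem:gradient}
Let $E_u$ be a vector field on $B$ depending linearly on $u\in\R^k$, such that the vectors $E_u(x)$ span $T_xB$ for every $x$. Let $q$ be a nondegenerate quadratic form on $\R^k$. Then
$$
K=p(E_u)-\tfrac12|u|^2+q(v)
$$
is a tame model, and every cycle along which $E_u$ vanishes is trivial. In particular, if $\Theta:B\to\R^k$ is an immersion and $E_u=\nabla\langle u,\Theta\rangle$ for some Riemannian metric, then $K$ is acyclic.
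\end{lemma}
\begin{proof}
Nondegeneracy follows from Lemma~\ref{lem:square} with $R=0$. Since $K$ is affine in $p$, we have $|\frac{d}{ds}|p|^2|\leq C|p|^2$ for any Riemannian norm, as long as $\mu$ is bounded. So $K$ is tame.

Along a cycle we have $v=0$ and $\dot x=E_u$. If $E_u$ vanishes along it, then $x$ is constant and
$$
\langle u,\partial_uK\rangle=p(E_u)-|u|^2=-|u|^2.
$$
By \eqref{eq:cycle}, $u=0$. Then $p$ is constant, and \eqref{eq:cycle} says that $p$ annihilates $E_{u'}(x)$ for all $u'$. Hence $p=0$. For the last assertion, note that $\langle u,\Theta\rangle$ has derivative $|E_u|^2$ along a cycle.
\end{proof}
When $E_u=\nabla\langle u,\Theta\rangle$ and $q(v)=\frac12|v|^2$, we call $K$ the \emph{gradient model} of $\Theta$. It has index $k$.

\section{Extending the metric over a filling}
The following statement is the main step of the construction.
\begin{proposition}\label{prop:filling}
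Let $B$ be a compact manifold each of whose boundary components is identified with $N$. There is an acyclic tame $25$-model $K$ on $B$ such that, in a collar $N\times[0,1]$ of each boundary component,
\begin{equation}\label{eq:boundary}
K=H_N+u_0p_r+q_0(\mu).
\end{equation}
Here $r$ is the collar coordinate, which increases inward, and $u_0$ is the first component of $u$.
\end{proposition}

\subsection{The model}
Write
$$
u=(u_0,u_1,u_2,u_3)\in\R\times\C\times\C\times\R^{20},\qquad v=(v_0,v_1)\in\R^5\times\R^{20}.
$$
Consider the following maps on $N$:
$$
\theta_1=e^{2\pi it/\ell},\qquad \theta_2=e^{i(\varphi-\alpha t/\ell)},\qquad \text{and an immersion }\theta_3:N\to\R^{20}.
$$
The pair $(\theta_1,\theta_2)$ is an immersion of the base torus. Put $f_j=\langle u_j,\theta_j\rangle$ for $j=1,2,3$. Gradients on $N$ refer to the Riemannian metric whose dual norm is $p_t^2+p_\varphi^2+|\xi|^2$. We write $\nabla=\nabla^h+\nabla^v$ for their horizontal and vertical parts.

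Fix disjoint collars $N\times[0,11]$ of the boundary components, and choose smooth functions of $r$ as follows.
\begin{itemize}
\item The functions $\sigma_1,\sigma_2,\chi,\kappa$ take values in $[0,1]$. They equal $0$ to the left and $1$ to the right of the intervals $[1,2]$, $[2,3]$, $[6,7]$, $[9,10]$ respectively.
\item The function $\psi$ equals $\pi$ for $r\leq3$ and $0$ for $r\geq5$. It satisfies $\psi'<0$ on $(3,5)$ and $\psi(4)=\pi/2$.
\item The function $\delta$ equals $1$ for $r\leq4$ and $0$ for $r\geq8$. It satisfies $\delta'<0$ on $(4,8)$.
\end{itemize}
On each collar define
\begin{equation}\label{eq:model}
K=p(E)+Q_\psi(\delta\xi,v_0)+\tfrac12|v_1|^2-\tfrac12|u|^2,
\end{equation}
where
\begin{align*}
E&=u_0\partial_r+(1-\sigma_1)a_2\partial_t+(1-\sigma_2)a_1\partial_\varphi+\sigma_1\nabla f_1+\sigma_2\nabla f_2+\chi\nabla^vf_3+\kappa\nabla^hf_3,\\
Q_\psi(\xi,v_0)&=\tfrac12|\xi_+|^2+\tfrac12\cos\psi\,\bigl(|\xi_-|^2-|v_0|^2\bigr)+\sin\psi\,\langle\xi_-,v_0\rangle.
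\end{align*}
As $r$ increases, the parameters $u_1,u_2$ first take over the roles of $a_2,a_1$. Next, $\xi_-$ and $v_0$ exchange their signs, so that the vertical part of $K$ becomes positive definite. This part then decreases to zero while $u_3$ is coupled to the fibers. Finally, $E$ becomes a gradient.

For $r\leq1$, formula \eqref{eq:model} reduces to \eqref{eq:boundary}. For $r\geq10$ it reads
\begin{equation}\label{eq:core}
K=p\bigl(\nabla\langle u,\Theta\rangle\bigr)-\tfrac12|u|^2+\tfrac12\bigl(|v_1|^2-|v_0|^2\bigr),\qquad \Theta=(r,\theta_1,\theta_2,\theta_3),
\end{equation}
where the collar carries the product Riemannian metric. Extend this metric to $B$. Since $\dim B=11$, we can extend $\Theta$ to an immersion of $B$ into $\R^{25}$. We define $K$ by \eqref{eq:core} outside the collars, and we set $r=11$ there.

\begin{lemma}
The function $K$ is a model.
\end{lemma}
\begin{proof}
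For $r\leq3$, the variables $c_1,c_2,\eta,\zeta,v$ enter only through their squares. Apply Lemma~\ref{lem:square} to $(p_r,p_t,p_\varphi)$, with $R=0$ and with $(a_1,a_2,u)$ in place of $u$. We must check that the vectors $E$ span $\partial_r,\partial_t,\partial_\varphi$ as $(a_1,a_2,u)$ varies. The parameter $u_0$ gives $\partial_r$. One of $a_2,u_1$ gives $\partial_t$. One of $a_1,u_2$ gives $\partial_\varphi$ modulo $\partial_t$.

For $3\leq r\leq6$, the form $Q_\psi(\delta\xi,v_0)$ is nondegenerate because $\delta>0$. Lemma~\ref{lem:square} applies to the separate variables $(p_r,p_t,p_\varphi)$ and $u$, since $u_0,u_1,u_2$ give all three directions.

For $r\geq6$ we have $Q_\psi(\delta\xi,v_0)=\frac12\delta^2|\xi|^2-\frac12|v_0|^2$, and we apply Lemma~\ref{lem:square} with $R=\frac12\delta^2|\xi|^2$. If $r<8$, then $\ker R=\{\xi=0\}$, and $u_0,u_1,u_2$ suffice as before. If $r\geq8$, then $\chi=1$, and $u_3$ gives in addition all vertical directions modulo the horizontal ones. Outside the collars we use that $\Theta$ is an immersion.
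\end{proof}

\subsection{Absence of cycles}
We first give a criterion for triviality.
\begin{lemma}\label{lem:finish}
A cycle along which $r<8$, $\xi=0$ and $\mu=0$ is trivial.
\end{lemma}
\begin{proof}
The function $K$ vanishes identically on $\{p_w=p_y=p_z=0,\ \mu=0\}$. So the momenta are constant along the cycle. The coordinates $r,t,\varphi,y,z$ are constant as well. The velocity $\dot w$ is constant, hence zero by Lemma~\ref{lem:lift}. Thus $\partial_pK=0$. The function $\partial_\mu K$ is constant, hence zero by \eqref{eq:cycle}. Since $K$ is nondegenerate, $p=0$.
\end{proof}

\begin{lemma}
The model $K$ is acyclic.
\end{lemma}
\begin{proof}
A cycle which avoids $\{r<11\}$ is trivial by Lemma~\ref{lem:gradient}. On $\{r<11\}$ we have $\dot r=u_0$. If a cycle meets this set, then $u_0=0$, as one sees at a minimum of $r$. So $r$ is constant, and there are four cases according to its value.

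\smallskip
\emph{Case 1: $r\leq3$.} Here $v=0$ and $u_3=0$, and $K$ does not depend on $(w,y,z)$. We first show that $t$ and $\varphi$ are constant.

If $r\leq2$, then $\dot\varphi=a_1$ and $\dot c_1=a_1^2$. Hence $a_1=0$, and $\varphi$ and $a_2$ are constant. By Lemma~\ref{lem:lift}, $t$ is periodic. It solves the autonomous scalar equation $\dot t=(1-\sigma_1)a_2+\sigma_1\partial_tf_1$, so it is constant.

If $2\leq r\leq3$, then by \eqref{eq:partials} the vector $(\dot t,\dot\varphi)$ is the gradient of
$$
F=(1-\sigma_2)c_1+f_1+\sigma_2f_2,
$$
viewed as a function of $(t,\varphi)$ with $p_w$ fixed. Since $F$ is a function on $T^*N$, it is periodic along the cycle. So the gradient vanishes along the cycle.

In both situations $E=0$ and $\xi$ is constant. Let $\bar p$ be the horizontal vector whose components are the means of $p_t$ and $p_\varphi$. For $j=1,2$, condition \eqref{eq:cycle} gives $u_j=\sigma_j\,d\theta_j(\bar p)$. Thus $u_j$ is orthogonal to $\theta_j$, that is, $f_j=0$ along the cycle. The second partial derivatives of $f_j$ are multiples of $f_j$, so they vanish too. It follows that
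$$
\dot p_t=-\partial_tK=-|\eta|^2-|\zeta|^2.
$$
Hence $\eta=\zeta=0$, and $y,z$ are constant. By Remark~\ref{rem:mean}, $\partial_{c_2}K=c_2$ has mean zero, so $c_2=0$. Put $\lambda=(a_1,a_2,c_1,u)$. By Remark~\ref{rem:mean} and \eqref{eq:cycle}, $\partial_\lambda K$ has mean zero. On the other hand,
$$
\langle\lambda,\partial_\lambda K\rangle=p(E)-|\lambda|^2=-|\lambda|^2.
$$
Therefore $\lambda=0$, and Lemma~\ref{lem:finish} applies.

\smallskip
In the next two cases $3<r<8$, and $(\dot t,\dot\varphi)=\nabla(f_1+f_2)$. So this gradient vanishes along the cycle, and $t,\varphi$ are constant. Then
$$
\langle u_1,\partial_{u_1}K\rangle+\langle u_2,\partial_{u_2}K\rangle=-|u_1|^2-|u_2|^2,
$$
and \eqref{eq:cycle} gives $u_1=u_2=0$. Also $v_1=0$.

\smallskip
\emph{Case 2: $3<r<5$.} Here $u_3=0$. Since $K$ does not depend on $(w,y,z)$, the vector $\xi$ is constant. Thus $\partial_{v_0}K=\delta\sin\psi\,\xi_--\cos\psi\,v_0$ is constant, and it vanishes by \eqref{eq:cycle}. So there is $\omega\in\R^5$ with
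$$
\delta\xi_-=\omega\cos\psi,\qquad v_0=\omega\sin\psi.
$$
At the point $(\delta\xi,v_0)$ we compute
$$
\partial_\psi Q_\psi=\tfrac12\sin\psi\,|\omega|^2,\qquad 2Q_\psi=\delta^2|\xi_+|^2+\cos\psi\,|\omega|^2.
$$
Using $\partial_{v_0}Q_\psi=0$ and Euler's identity for the quadratic form $Q_\psi$, we obtain
$$
-\dot p_r=\partial_rK=\tfrac12\psi'\sin\psi\,|\omega|^2+\frac{\delta'}{\delta}\Bigl(\delta^2|\xi_+|^2+\cos\psi\,|\omega|^2\Bigr).
$$
We have $\psi'\sin\psi<0$ and $\delta'\leq0$, and $\delta'=0$ unless $\cos\psi>0$. Both terms are therefore nonpositive, and the periodicity of $p_r$ forces $\omega=0$. Thus $\xi_-=0$ and $v_0=0$. Now $\dot p_t=-\delta^2|\eta|^2$, so $\eta=0$, and $y,z$ are constant. By Remark~\ref{rem:mean}, $\partial_{c_2}K=\delta^2c_2$ has mean zero. Hence $\xi=0$ and $\mu=0$, and Lemma~\ref{lem:finish} applies.

\smallskip
\emph{Case 3: $5\leq r<8$.} Here $v_0=0$. The velocity is $\delta^2\xi^\sharp+\chi\nabla^vf_3$, where $\xi^\sharp$ is the vertical vector dual to $\xi$. Let $I$ be the mean of $df_3(\xi^\sharp)=p(\nabla^vf_3)$. The function
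$$
\dot f_3=\delta^2\,df_3(\xi^\sharp)+\chi\,|\nabla^vf_3|^2
$$
has mean zero, so $I\leq0$. Pairing \eqref{eq:cycle} with $u_3$ gives $|u_3|^2=\chi I$. Hence $u_3=0$, and so $\mu=0$. Then $\dot p_r=-\delta\delta'|\xi|^2$ with $\delta\delta'<0$. Therefore $\xi=0$, and Lemma~\ref{lem:finish} applies.

\smallskip
\emph{Case 4: $8\leq r<11$.} On $\{r\geq8\}$ the model has the form considered in Lemma~\ref{lem:gradient}. With $F=f_1+f_2+\kappa f_3$, the velocity is $E=\nabla^hF+\nabla^vf_3$. Thus
$$
\dot F=|\nabla^hF|^2+\kappa\,|\nabla^vf_3|^2,
$$
and $\nabla^hF=0$ along the cycle. Then $\dot f_3=|\nabla^vf_3|^2$, so $E=0$ along the cycle. It is trivial by Lemma~\ref{lem:gradient}.
\end{proof}

\subsection{Bounds on the momenta}
The next lemma completes the proof of Proposition~\ref{prop:filling}.
\begin{lemma}
The model $K$ is tame.
\end{lemma}
\begin{proof}
Consider a solution on $[0,S)$, with $S<\infty$ and $\mu(s)$ bounded. Since $\dot r=u_0$ on $\{r<11\}$, the function $r$ is Lipschitz along the solution and has a limit at $S$. So the solution eventually stays in one of the regions $\{r<6\}$, $\{5<r<9\}$, $\{r>8\}$. In the last one, Lemma~\ref{lem:gradient} applies. In the other two, we first bound $\xi$.

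On $\{r<6\}$, the momenta $p_w,p_y,p_z$ are constant. Hence $a_1,a_2$ are bounded, and so are $\dot t$ and $t$. Thus $\xi$ is bounded.

On $\{5<r<9\}$, we have $K=\frac12\delta^2|\xi|^2+p(E)$ up to a function of $\mu$, and $E$ is a vector field depending only on $u$. The function $|\xi|^2$ Poisson commutes with $\delta(r)^2|\xi|^2$. Since $\kappa=0$, the flow of $E$ maps vertical tori to vertical tori. So the Poisson bracket of $|\xi|^2$ with $p(E)$ is a quadratic form in $\xi$ alone. Hence $|\frac{d}{ds}|\xi|^2|\leq C|\xi|^2$, and $\xi$ is bounded.

In both regions, \eqref{eq:partials} and \eqref{eq:model} now show that $(p_r,p_t,p_\varphi)$ satisfies an affine equation with bounded coefficients. It is therefore bounded.
\end{proof}

\section{A complete simply connected manifold without closed geodesics}
\subsection{The manifolds $P_m$}
Replacing the coordinate $\varphi$ by $\varphi-\alpha t/\ell$ shows that $N$ is diffeomorphic to $N'\times S^1$, where $N'$ is the mapping torus of $A\oplus A$ on $V/\Lambda$. Thus $N$ bounds the orientable $11$-manifold $N'\times D^2$. Perform surgery along finitely many interior circles generating its fundamental group. This gives a compact simply connected manifold $B$ with $\partial B=N$.

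Put $B_1=B_m=B$. For $1<j<m$, let $B_j$ be the interior connected sum of two copies of $B$. It is simply connected and has two boundary components. Define
$$
R_j=N^{j-1}\times B_j\times N^{m-j},\qquad 1\leq j\leq m.
$$
Each boundary component of $R_j$ is identified with $N^m$. Joining consecutive pieces by cylinders, we obtain the compact manifold
$$
P_m=R_1\cup\bigl(N^m\times[0,1]\bigr)\cup R_2\cup\dots\cup\bigl(N^m\times[0,1]\bigr)\cup R_m
$$
of dimension $10m+1$.

\begin{lemma}\label{lem:pi1}
The manifold $P_m$ is simply connected.
\end{lemma}
\begin{proof}
The inclusion of either boundary component of $R_j$ induces the projection $\pi_1(N)^m\to\pi_1(N)^{m-1}$ that forgets the $j$-th factor. By van Kampen's theorem and induction, the part of $P_m$ from $R_1$ to $R_j$ has fundamental group $\pi_1(N)^{m-j}$, the quotient of $\pi_1(N)^m$ by its first $j$ factors. Take $j=m$.
\end{proof}

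\subsection{The metric}
Let $X$ be a compact connected manifold of dimension $d$, and assume $m\geq26+2d$. Fix a Riemannian metric on $X$ and an immersion $\theta_X:X\to\R^{2d}$. We call the sets $X\times R_j$ the \emph{blocks} of $M=X\times P_m$, and the sets $X\times N^m\times[0,1]$ its \emph{necks}.

Reorder the factors of the $j$-th block as $N^{m-1}\times(B_j\times X)$. On $B_j\times X$, take the sum of three models: the $25$-model of Proposition~\ref{prop:filling}, the gradient model of $\theta_X$, and $q_0$ in the remaining parameters. This is an acyclic tame $(m-1)$-model. We give the block its compactification as a metric.

Near the boundary of the block all $m$ factors $N$ are present. By \eqref{eq:boundary}, the metric there is
\begin{equation}\label{eq:wall}
\sum_{i=1}^mH_N^i+p\bigl(\nabla\langle u,\Theta_j\rangle\bigr),\qquad u=(c_1^1,\dots,c_1^m).
\end{equation}
Here the gradient refers to the product metric on $X\times\R$, and $\Theta_j:X\times\R\to\R^m$ is the immersion $(r,\theta_X)$ followed by a coordinate inclusion $\R^{1+2d}\to\R^m$. The component $r$ occupies some coordinate $i(j)\neq j$. In particular,
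\begin{equation}\label{eq:exit}
\dot r=c_1^{i(j)}\qquad\text{near the boundary of the $j$-th block.}
\end{equation}

Consider the neck between the blocks $j$ and $j+1$, with coordinate $\rho\in[0,1]$. The collar coordinates of the two blocks extend to it as $r=-\rho$ and $r=\rho-1$. Since $m\geq2(d+1)$, there is an immersion $X\times[0,1]\to\R^m$ equal to $\Theta_j$ near $\rho=0$ and to $\Theta_{j+1}$ near $\rho=1$. We give the neck the compactification of its gradient model as a metric. By \eqref{eq:wall}, the metrics on the blocks and necks fit together into a smooth metric $g$ on $M$. Its index, computed on a neck, is $4m+m=5m$.

\subsection{Geodesics across the blocks}
\begin{lemma}\label{lem:noreturn}
Suppose that a geodesic of $g$ lies on the boundary of a block at some time, and in the interior of that block at a later time. Then it remains in the interior from then on.
\end{lemma}
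\begin{proof}
Let $j$ be the number of the block and $s_1$ the later time. Let $s_0<s_1$ be the last time before $s_1$ at which the geodesic lies on the boundary. Then $\dot r>0$ at some time in $(s_0,s_1)$ close to $s_0$. By \eqref{eq:exit}, $c_1^{i(j)}>0$ at that time. By Proposition~\ref{prop:compactify}(1), this function stays positive as long as the geodesic stays in the block. So $\dot r>0$ whenever the geodesic is near the boundary, and $r$ cannot return to $0$.
\end{proof}

\begin{remark}
No geodesic joins the first block to the third, since it would have to cross the second. Thus $(M,g)$ is not geodesically connected.
\end{remark}

Together with Lemma~\ref{lem:pi1}, the next statement proves Theorem~\ref{thm:product}, and hence Theorem~\ref{thm:main}.
\begin{corollary}
The metric $g$ on $X\times P_m$ is geodesically complete and has no closed geodesic.
\end{corollary}
\begin{proof}
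By Lemma~\ref{lem:noreturn}, a closed geodesic which meets the interior of a block is contained in it. A closed geodesic which meets no such interior is contained in a neck. On each block and each neck, $g$ is the compactification of an acyclic model. So Proposition~\ref{prop:compactify}(2) excludes both possibilities.

Now consider a geodesic defined on $[0,S)$, with $S<\infty$. By Lemma~\ref{lem:noreturn}, it eventually stays in a single block or a single neck. The corresponding model is tame, so the velocity is bounded by Proposition~\ref{prop:compactify}(3). Hence the geodesic extends beyond $S$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:topology}]
For (1), every finitely presented group is the fundamental group of a compact $4$-manifold $X$, and $\pi_1(X\times P_{34})=\pi_1(X)$. For (2), take $X=S^d$ with $2\leq d\leq11$, and $m\geq48$. For (3), take $X=S^2\times S^2$. The rational cohomology algebra of $X\times P_{34}$ then requires at least two generators. By Vigu\'e-Poirrier and Sullivan \cite{VS}, the free loop space of a compact simply connected manifold with this property has unbounded rational Betti numbers.
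\end{proof}

\begin{thebibliography}{99}
\bibitem{Allout} S. Allout, \emph{Closed locally symmetric spacetimes}, arXiv:2610.25542 (2026).
\bibitem{ABZ} S. Allout, A. Belkacem and A. Zeghib, \emph{On closed geodesics in Lorentz manifolds}, Geom. Funct. Anal. \textbf{34} (2024); arXiv:2307.16810.
\bibitem{AC} S. Allout and S. Chaib, \emph{Closed geodesics on compact semi-Riemannian manifolds}, arXiv:2610.23552 (2026).
\bibitem{BM} K. Burns and V. S. Matveev, \emph{Open problems and questions about geodesics}, Ergodic Theory Dynam. Systems \textbf{41} (2021), 641--684.
\bibitem{DAmbra} G. D'Ambra, \emph{Isometry groups of Lorentz manifolds}, Invent. Math. \textbf{92} (1988), 555--565.
\bibitem{FJP} J. L. Flores, M. A. Javaloyes and P. Piccione, \emph{Periodic geodesics and geometry of compact Lorentzian manifolds with a Killing vector field}, Math. Z. \textbf{267} (2011), 221--233.
\bibitem{Galloway} G. J. Galloway, \emph{Closed timelike geodesics}, Trans. Amer. Math. Soc. \textbf{285} (1984), 379--388.
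\bibitem{GM} D. Gromoll and W. Meyer, \emph{Periodic geodesics on compact Riemannian manifolds}, J. Differential Geom. \textbf{3} (1969), 493--510.
\bibitem{LF} L. A. Lyusternik and A. I. Fet, \emph{Variational problems on closed manifolds}, Dokl. Akad. Nauk SSSR \textbf{81} (1951), 17--18.
\bibitem{PW} E. M. Patterson and A. G. Walker, \emph{Riemann extensions}, Quart. J. Math. Oxford \textbf{3} (1952), 19--28.
\bibitem{Suhr} S. Suhr, \emph{Closed geodesics in Lorentzian surfaces}, Trans. Amer. Math. Soc. \textbf{365} (2013), 1469--1486.
\bibitem{Tipler} F. J. Tipler, \emph{Existence of closed timelike geodesics in Lorentz spaces}, Proc. Amer. Math. Soc. \textbf{76} (1979), 145--147.
\bibitem{VS} M. Vigu\'e-Poirrier and D. Sullivan, \emph{The homology theory of the closed geodesic problem}, J. Differential Geom. \textbf{11} (1976), 633--644.
\bibitem{Whitney} H. Whitney, \emph{Differentiable manifolds}, Ann. of Math. \textbf{37} (1936), 645--680.
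\end{thebibliography}
\end{document}
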